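\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\m}{\mathfrak m}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}
\title[The entanglement membrane in higher dimensions]{The entanglement membrane of random unitary circuits in two and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

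\begin{document}

\begin{abstract}
We prove the minimal membrane conjecture for Haar random circuits in every space dimension $d\ge2$ and at every fixed local dimension. After rescaling, the von Neumann entropy of a region converges to the least area of a hypersurface in space-time, measured with a deterministic norm. The result covers product initial states and the operator entanglement of the circuit. We also show that the entanglement spectrum is asymptotically flat.
\end{abstract}
\maketitle

\section{Introduction}

A random unitary circuit applies independent random gates to neighbouring qudits of a lattice. It is the standard minimal model of chaotic quantum dynamics. Nahum, Ruhman, Vijay and Haah \cite{NRVH} conjectured that its entanglement has a geometric description on large scales. The entropy of a region $A$ at time $t$ should be the least cost of a hypersurface in space-time that ends on $\partial A$. The cost should be the integral of a \emph{membrane tension} depending only on the orientation of the hypersurface. Jonay, Huse and Nahum \cite{JHN} developed this picture and extended it to operators, and Mezei \cite{Me} derived it in holographic theories.

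For random circuits the evidence is of several kinds. When the local dimension $q$ tends to infinity, the entropy is given by a minimal cut through the circuit \cite{NRVH}. Related formulas are theorems for random tensor networks of large bond dimension \cite{HNQ,CLP}. At fixed $q$ the mean purity is a partition function of domain walls \cite{NVH,vK}, and replica calculations give corrections in $1/q$ for chains \cite{ZN}. Some chains with special gates are exactly solvable \cite{RRC}. For $d\ge2$ the conjecture has been tested numerically with Clifford gates \cite{SSLT}. At fixed $q$, counting cut wires bounds the entropy from above and the purity bounds it from below, but the two bounds do not match. To our knowledge, even the convergence of the rescaled entropy was open for $d\ge2$.

At fixed $q$ the entropy is not given as a minimum over cuts of local weights. Hence the theory of minimal cuts in random media \cite{CT} does not apply. For $d\ge2$ there is the further difficulty that the optimal membranes are curved and may change topology, so that flat interfaces alone do not settle the question.

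Our main result, Theorem~\ref{thm:main}, proves the membrane formula for all $d\ge2$ and $q\ge2$. It allows arbitrary Jordan measurable regions and all macroscopic times. Theorem~\ref{thm:var} is a variance bound for the entanglement spectrum, which is needed in the proof.

The proof has a geometric part and a probabilistic part. The geometric part constructs the tension. It combines the Lov\'asz extension of a submodular function \cite{Lo} with a tiling argument for almost additive functions, as used in \cite{SSV}. The lower bound then passes to the dual problem of maximal flows \cite{St}, known in this context as bit threads \cite{FH,AM}. The probabilistic part shows that flows through consecutive layers of the circuit can be joined without loss. Here we use gate teleportation \cite{GC}, the multi-party decoupling method of Colomer and Winter \cite{CW}, the second moment formulas of \cite{NVH,vK}, and an entropy production argument in the spirit of \cite{GPV}.

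Section~\ref{s:not} states the results and Section~\ref{s:idea} outlines the argument. Section~\ref{s:tel} proves the variance bound, Section~\ref{s:ten} constructs the tension, and Section~\ref{s:comp} treats the composition of layers. The main theorem is proved in Section~\ref{s:proof} and applied in Section~\ref{s:app}.

\section{Notation and main results}\label{s:not}

Fix $d\ge2$ and $q\ge2$. We write $\log$ for the logarithm to base $q$, and measure all entropies in this base. The letter $c$ denotes constants depending only on $d$ and $q$. Limits $N\to\infty$ are taken along even integers.

Let $\Lambda=(\Z/N\Z)^d$, $n=N^d$ and $\T=(\R/\Z)^d$. Each site of $\Lambda$ carries a qudit $\mathbb C^q$. For $C\subseteq\Lambda$, let $\Per(C)$ be the number of edges with exactly one endpoint in $C$. For $A\subseteq\T$ put $A_N=\{v\in\Lambda\mid v/N\in A\}$. A function $x$ on $\T$ is identified with $v\mapsto x(v/N)$, and $x(C)=\sum_{v\in C}x(v/N)$.

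The \emph{layer} $(i,j)$ consists of the edges $\{v,v+e_i\}$ with $v_i\equiv j\bmod2$. A \emph{sweep} applies the layers $(1,0),(1,1),\dots,(d,0),(d,1)$ in this order, with an independent Haar distributed gate in $U(q^2)$ on each edge. Thus a sweep uses each edge once.

The initial state is specified by a set $R\subseteq\Lambda$. Each site of $R$ is maximally entangled with its own reference qudit, and each other site is in an arbitrary pure state. For $R=\emptyset$ this is a product state. For $R=\Lambda$ the evolved state is the \emph{Choi state} of the circuit.

For $B\subseteq R$ and $A\subseteq\Lambda$, the subsystem $X=(B,A)$ consists of the reference qudits of $B$ and the lattice qudits of $A$. Let $\rho_X$ be its density matrix after $D$ sweeps and $S=S(B,A)=-\Tr\rho_X\log\rho_X$. Given the circuit, sample an eigenvalue $\lambda$ of $\rho_X$ with probability $\lambda$ and put $I=-\log\lambda$. Then $S$ is the conditional mean of $I$.

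\begin{Definition}
Let $\sigma$ be a norm on $\R^d\times\R$, let $t>0$, and let $A\subseteq\T$ and $B\subseteq\Omega\subseteq\T$. The \emph{least membrane cost} is
\begin{equation}\label{eq:m}
\m=\inf_E\Bigl\{\int_{\partial^*E}\sigma(\nu_E)\,d\mathcal H^d+|(E_0\cap\Omega)\triangle B|+|E_t\triangle A|\Bigr\}.
\end{equation}
Here $E$ runs over the sets of finite perimeter in $\T\times(0,t)$. Its reduced boundary in this open slab is $\partial^*E$, with unit normal $\nu_E$, and $E_0,E_t$ are its traces.
\end{Definition}

Equivalently, $\m$ is the infimum over $u\in C^\infty(\T\times[0,t])$ of
\begin{equation}\label{eq:J}
J(u)=\int_0^t\!\!\int_\T\sigma(\nabla u,\partial_su)+\int_\Omega|u(\cdot,0)-1_B|+\int_\T|u(\cdot,t)-1_A|.
\end{equation}
One inequality is the coarea formula. For the other, approximate $1_E$ strictly in $BV$ by smooth functions; the traces and the first integral then converge \cite[Chapters 2 and 3]{AFP}.

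\begin{Theorem}\label{thm:main}
There is a norm $\sigma$ on $\R^d\times\R$, depending only on $d$ and $q$, with the following property. Let $t>0$, and let $A\subseteq\T$ and $B\subseteq\Omega\subseteq\T$ be Jordan measurable. Take $R=\Omega_N$, $D=\lfloor tN\rfloor$ and $X=(B_N,A_N)$. Then
\[
\lim_{N\to\infty}\E\Bigl|\frac{S}{N^d}-\m\Bigr|=\lim_{N\to\infty}\E\Bigl|\frac{I}{N^d}-\m\Bigr|=0.
\]
The norm is even in each coordinate. With $c_q=\log\frac{q^2+1}{2q}>0$, it satisfies
\begin{equation}\label{eq:bounds}
\max\{|\tau|,\,c_q\|p\|_\infty\}\le\sigma(p,\tau)\le|\tau|+2\|p\|_1.
\end{equation}
\end{Theorem}

\begin{Theorem}\label{thm:var}
For all $N$, $D$, $R$ and $X$ we have $\Var S\le\Var I\le c\,(D+1)N^d$.
\end{Theorem}

\begin{Remark}
(a) A membrane with unit spatial normal $p$ moving at speed $v$ has tension $\sigma(p,v)$. This is the function $\mathcal E(\vec v)$ of \cite{JHN}. For $\Omega=\emptyset$ the membrane ends freely at time $0$.

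(b) The proof uses only the second moments of the gates and their invariance under Weyl operators, transposition and exchange of the two qudits. It therefore also applies to uniform Clifford gates for prime $q$, with their own norm $\sigma$.

(c) For $D$ of order $N$, the bound of Theorem~\ref{thm:var} is $o(N^{2d})$ precisely when $d\ge2$. We do not treat $d=1$, other R\'enyi entropies, or the exact value of $\sigma$.
\end{Remark}

\section{Outline of the argument}\label{s:idea}

By Theorem~\ref{thm:var} it suffices to find the limit of $\E S/n$. We slice the circuit into layers of $hN$ sweeps, with $h$ small, and proceed in three steps.

\begin{enumerate}
\item The mean entropy of the Choi state of one layer extends from pairs of sets to a convex functional of pairs of functions. On smooth functions this functional is almost additive in space, and is close to the integral of a norm $\sigma$.
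\item The mean entropy is subadditive in time. Following the level sets of a smooth function $u$ through the layers gives $\E S/n\le J(u)+o(1)$.
\item A maximal flow assigns a density $x_s$ to each time $s$. By convexity, the layer between times $s$ and $s+h$ has entropy at least $x_{s+h}(A)-x_s(B)$, up to a small error, for all sufficiently regular sets. We show that bounds of this form survive composition.
\end{enumerate}

The last step is the main one, and it is false for general unitaries: a layer could undo the entanglement created before it. We place $o(N)$ sweeps between consecutive layers and show that they prevent this. Second moments are used only for these buffers. The layers themselves enter through their von Neumann entropies, which is why the constant is sharp.

\section{Circuits as measured product states, proof of Theorem~\ref{thm:var}}\label{s:tel}

We use the following standard facts. In the first two the global state is pure, and $|X|$ is the number of qudits in $X$.
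\begin{enumerate}
\item[(E1)] The entropy is submodular, $S(X)=S(X^c)$, and $|S(X)-S(Y)|\le|X\triangle Y|$. For disjoint $X,Y$ we have $S(X\cup Y)\ge|S(X)-S(Y)|$. A two-qudit gate changes $S(X)$ by at most $2$.
\item[(E2)] A projective measurement with $k$ outcomes, acting inside $X$ or inside $X^c$, lowers the mean of $S(X)$ by an amount in $[0,\log k]$.
\item[(E3)] For any state, $\rho_{XY}\le q^{|Y|}\rho_X\otimes1$ and $q^{-|Y|}\le\Tr\rho_{XY}^2/\Tr\rho_X^2\le q^{|Y|}$.
\end{enumerate}

A \emph{string} is a tensor product of Weyl (generalized Pauli) operators. Strings form an orthogonal basis of operators. The support of a string is the set of qudits on which it is not the identity. The law of a gate is \emph{invariant} if left and right multiplication by strings preserves it, up to phases. The Haar measure is invariant. So is the law of a uniformly random string, which we call an \emph{idle} gate. In this section the gates are independent with arbitrary invariant laws.

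Let $\Phi$ denote the standard maximally entangled vector. To a gate $U$ assign the vector $\Xi(U)=(U\otimes1)\Phi$ on two output and two input qudits. Form the tensor product of these vectors with the initial state. Pair each input qudit with the qudit that feeds it in the circuit, and measure all pairs in the Bell basis. By the teleportation identity the outcome $\mu$ is uniformly distributed. The unpaired qudits are left in the state $\psi(U,\mu)$ produced by the circuit with a Weyl operator inserted on each wire. By invariance, $\psi(U,\mu)$ has the law of the output of the circuit.

Let $F_D(B,A)$ be the mean entropy of $(B,A)$ in the Choi state of $D$ sweeps.

\begin{Lemma}\label{l:sub}
Let $V$ consist of $D\ge1$ sweeps and be independent of the pure state $\psi$. Then for every $C\subseteq\Lambda$,
\[
\E S_{V\psi}(B,A)\le\E S_\psi(B,C)+F_D(C,A).
\]
\end{Lemma}
\begin{proof}
In the tensor product of $\psi$ and the Choi state of $V$, consider the union of $(B,C)$ and $(C,A)$. Measure each lattice qudit of $\psi$ together with the corresponding reference qudit of $V$ in the Bell basis. Every pair lies on one side of the cut, so (E2) applies. The resulting state is $VP\psi$ for a uniform string $P$, and $VP$ has the law of $V$.
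\end{proof}

\begin{Lemma}\label{l:repl}
Replacing the law of one gate by another invariant law changes $\E S(B,A)$ by at most $12$. There is no change if $A$ contains all or none of the sites within $\ell^\infty$-distance $2D+2$ of the gate.
\end{Lemma}
\begin{proof}
Fix all other gates. Let $Y$ consist of the two output qudits of the gate and their partners, if they have any. First measure only the pairs outside $Y$. The mean entropy of $X\cup Y$ then does not depend on the gate, since the gate acts inside $Y$. Measuring the remaining pairs changes this mean by at most $4$. Removing the unpaired qudits of $Y\setminus X$ changes it by at most $2$. This proves the first claim. For the second, note that a change of the gate multiplies the circuit from the left by a unitary supported in its forward light cone.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:var}]
We regard the randomness of the gates as part of the Hilbert space. For each gate, the function $U\mapsto\Xi(U)$ is a unit vector in an $L^2$-space with values in $(\mathbb C^q)^{\otimes4}$. Let $\Psi$ be the tensor product of these vectors and of the $n$ initial vectors. It has at most $c(D+1)n$ factors. Let $\Pi_g$ be the projection onto the vector of factor $g$. The $\Pi_g$ commute, and their product projects onto $\Psi$.

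Expand in the Bell bases. Vectors become functions of $(U,\mu)$ with values in the output space, and $\Psi$ becomes $\psi(U,\mu)$. For such a function $\Theta$, let $N_1(\Theta)$ be the mean over $(U,\mu)$ of the sum of its Schmidt coefficients across $X$. This is a norm.

A Weyl operator on a paired qudit permutes the outcomes $\mu$, up to phases. On an unpaired qudit it is a local unitary. In both cases it preserves $N_1$. For a gate $g$, the operator $\Pi_g$ has the kernel $|\Xi(U)\rangle\langle\Xi(U')|$, which is a combination of $q^8$ strings with coefficients of modulus at most $q^{-4}$. Hence
\begin{equation}\label{eq:N1}
N_1(\Pi_g\Theta)\le q^4N_1(\Theta).
\end{equation}
The same holds for the initial factors.

Fix an integer $M$. Split the Schmidt decomposition of $\psi(U,\mu)$ according to the value $j$ of $\min\{\lfloor I\rfloor,M\}$. This gives an orthogonal sum $\Psi=\sum_{j=0}^M\Psi_j$, in which $\pi_j=\|\Psi_j\|^2$ is the probability of the value $j$. The Schmidt coefficients of $\Psi_k$ are at most $q^{-k/2}$, and $N_1(\Psi_j)\le q^{(j+1)/2}\pi_j$ for $j<M$. By \eqref{eq:N1} and the duality of trace norm and operator norm,
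\[
|\langle\Psi_k,\Pi_g\Psi_j\rangle|\le c\,q^{-(k-j)/2}\pi_j\qquad(j<k).
\]
Put $\Theta=\sum_jj\Psi_j$. Since $(1-\Pi_g)\Psi=0$, the symmetric matrix $\operatorname{Re}\langle\Psi_k,(1-\Pi_g)\Psi_j\rangle$ has zero row sums. Therefore
\[
\langle\Theta,(1-\Pi_g)\Theta\rangle=\sum_{j<k}(k-j)^2\operatorname{Re}\langle\Psi_k,\Pi_g\Psi_j\rangle\le c.
\]
The variance of $\min\{\lfloor I\rfloor,M\}$ equals $\langle\Theta,(1-\prod_g\Pi_g)\Theta\rangle$. As in the Efron--Stein inequality, $1-\prod_g\Pi_g\le\sum_g(1-\Pi_g)$. Let $M\to\infty$ to obtain the bound on $\Var I$. Finally $\Var S\le\Var I$, because $S$ is a conditional mean of $I$.
\end{proof}

\section{Almost additivity and the membrane tension}\label{s:ten}

An \emph{even box} is a set $Q=\Z^d\cap\prod_i[2a_i,2b_i)$ with integers $a_i<b_i$. We define $F_D^Q$ like $F_D$, using the Haar gates inside $Q$ and idle gates on the edges leaving $Q$. The lemmas of Section~\ref{s:tel} hold for these circuits as well.

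For real functions $u,w$ on $\Lambda$ define the Lov\'asz extension
\[
F_D(u,w)=\int_\R F_D(\{u>\lambda\},\{w>\lambda\})\,d\lambda,
\]
and likewise $F_D^Q(u,w)$. The set function $F_D$ is submodular and vanishes on $(\emptyset,\emptyset)$ and $(\Lambda,\Lambda)$. Its extension is therefore convex and positively homogeneous \cite{Lo}. It is unchanged by adding the same constant to $u$ and $w$, by changing both signs, and by translations in $2\Z^d$. By (E1) it is $1$-Lipschitz in $\ell^1$.

\begin{Lemma}\label{l:add}
Partition $\Lambda$ into even boxes $Q_j$ with all sides at least $L$. If $w$ changes by at most $\kappa$ along each edge, then
\[
\Bigl|F_D(u,w)-\sum_jF_D^{Q_j}(u,w)\Bigr|\le c\,\kappa D^2|\Lambda|/L.
\]
The same holds with an even box in place of $\Lambda$.
\end{Lemma}
\begin{proof}
Make the gates between different boxes idle, one at a time. There are at most $cD|\Lambda|/L$ of them, and afterwards the Choi state is a tensor product over the boxes. By Lemma~\ref{l:repl}, each replacement changes the integrand by at most $12$, and only for $\lambda$ in an interval of length $c\kappa D$.
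\end{proof}

We apply this to the affine functions $v\mapsto p\cdot v$ and $v\mapsto p\cdot v+\tau D$. Any two even boxes tile a common larger one by even translates. Comparing through the larger box shows that there is a number $G_D(p,\tau)$ with
\begin{equation}\label{eq:G}
\Bigl|\frac{F_D^Q(p\cdot v,\ p\cdot v+\tau D)}{D|Q|}-G_D(p,\tau)\Bigr|\le\frac{cD|p|}L
\end{equation}
for every even box $Q$ with sides at least $L$.

We also need the effect of a Haar gate on the mean purity \cite{NVH,vK}. Let $\mathsf p(C)=\E\Tr\rho_{B\cup C}^2$, where $B$ is any system on which the gates do not act. An independent gate on the edge $e$ \emph{crosses} $C$ if exactly one endpoint of $e$ lies in $C$. In that case
\begin{equation}\label{eq:pur}
\mathsf p_{\rm new}(C)=\frac q{q^2+1}\bigl(\mathsf p_{\rm old}(C\cup e)+\mathsf p_{\rm old}(C\setminus e)\bigr).
\end{equation}
Otherwise $\mathsf p(C)$ is unchanged.

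\begin{Proposition}\label{p:sigma}
As $D\to\infty$, the functions $G_D$ converge locally uniformly to a norm $\sigma$. This norm is even in each coordinate and satisfies \eqref{eq:bounds}.
\end{Proposition}
\begin{proof}
Apply Lemma~\ref{l:sub} to level sets and integrate. This shows that $D\mapsto DG_D(p,\tau)$ is subadditive, so $G_D$ converges pointwise. By (E1),
\[
|A|-|B|\le F_D^Q(B,A)\le|A\triangle B|+2D\Per_Q(B),
\]
where $\Per_Q$ counts edges inside $Q$. Hence $|\tau|\le G_D(p,\tau)\le|\tau|+2\|p\|_1$. Each $G_D$ is convex, positively homogeneous and even. The functions are thus uniformly Lipschitz, and the convergence is locally uniform.

The reflection $v_i\mapsto1-v_i$ preserves every layer. So $\sigma$ is even in each $p_i$, and then also in $\tau$. By convexity, $\sigma(p,\tau)\ge|p_i|\sigma(e_i,0)$.

It remains to show $G_D(e_i,0)\ge c_q$. Let $Q$ be a cube of side $L\gg D$, and let $A=B=\{v_i>\lambda\}$, with $\lambda$ at distance more than $2D+2$ from the two faces normal to $e_i$. Unfold \eqref{eq:pur} backwards in time, starting from $A$. Every set that occurs contains one of these faces and avoids the other. It therefore has a boundary edge on each of the $L^{d-1}$ lines in direction $e_i$. The two layers in this direction are consecutive, so in every sweep each line contains a crossing gate. Each crossing gate contributes total weight $q^{-c_q}$, and initial purities are at most $1$. The mean purity is thus at most $q^{-c_qDL^{d-1}}$. By Jensen's inequality, $F_D^Q(A,A)\ge c_qDL^{d-1}$. Integrate over $\lambda$ and let $L\to\infty$.
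\end{proof}

For smooth $u,w$ on $\T$, the cost of linear interpolation over a time $h$ is
\[
J_h(u,w)=\int_0^1\!\!\int_\T\sigma\bigl(h\nabla((1-\theta)u+\theta w),\ w-u\bigr)\,dx\,d\theta\ \ge\ \|w-u\|_1 .
\]

\begin{Lemma}\label{l:thin}
Let $0<h\le1/8$ and $D/N\to h$. Uniformly over $u,w$ with $C^2$-norms at most $M$,
\[
|F_D(u,w)/n-J_h(u,w)|\le h^{1/6}J_h(u,w)+cMh^{7/6}+o(1).
\]
\end{Lemma}
\begin{proof}
Put $r=h^{2/3}$ and $f=w-u$. Partition $\Lambda$ into even boxes with sides between $rN$ and $3rN$. All errors below are per site. Lemma~\ref{l:add} costs $cMh^2/r$.

In a box with centre $Nz$, replace $u$ by its affine Taylor polynomial at $z$, and $w$ by the same polynomial plus $f(z)$. This costs $c(Mr^2+r|\nabla f(z)|)$. By \eqref{eq:G} and homogeneity, the box then contributes $G_D(\frac DN\nabla u(z),f(z))$ per site, up to $cMh^2/r$. This equals $\sigma(h\nabla u(z),f(z))+o(1)$.

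Since $\sigma$ is Lipschitz and $h\le r$, the resulting Riemann sum differs from $J_h(u,w)$ by at most $c(Mr^2+r\|\nabla f\|_1)$. The total error is thus at most $c(Mh^{4/3}+r\|\nabla f\|_1)+o(1)$. Difference quotients give $\|\nabla f\|_1\le c(\kappa^{-1}\|f\|_1+\kappa M)$ for every $\kappa>0$. Take for $\kappa$ a large constant multiple of $h^{1/2}$, and use $\|f\|_1\le J_h(u,w)$.
\end{proof}

\section{Composition of layers}\label{s:comp}

We fix two intermediate scales,
\[
\ell=\lceil N(\ln N)^{-1/(2d)}\rceil,\qquad\beta=\lfloor\sqrt{\ell N}\rfloor,
\]
so that $\beta/\ell\to\infty$ and $\beta/N\to0$. Partition $\Lambda$ into $k\le\sqrt{\ln N}$ boxes with sides between $\ell$ and $2\ell$, called \emph{blocks}. A subset of $\Lambda$ is \emph{coarse} if it is a union of blocks. A subset of $R$ is coarse if it is the intersection of $R$ with such a union.

\begin{Definition}
Let $x,y$ be Lipschitz functions on $\T$ and let $\ve\ge0$. A sequence of random pure states \emph{carries} $(x,y)$ with error $\ve$ if, uniformly over coarse $B\subseteq R$ and $A\subseteq\Lambda$,
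\[
\E S(B,A)\ge y(A)-x(B)-\ve n-o(n).
\]
\end{Definition}

\begin{Proposition}\label{p:comp}
Let $\psi$ be the state of our model after $O(N)$ sweeps. Let $W$ consist of $3\beta$ further sweeps, and $V$ of $O(N)$ further sweeps. Suppose that $\psi$ carries $(x,y)$ with error $\ve$, that the Choi state of $V$ carries $(y,z)$ with error $\ve'$, and that $\sup|y|<1$. Then $VW\psi$ carries $(x,z)$ with error $\ve+\ve'$.
\end{Proposition}

The proof needs three lemmas. The first converts bounds on entropies into bounds on the purities of a single nearby state. Its second step is the decoupling argument of \cite{CW}.

\begin{Lemma}\label{l:smooth}
Suppose that the state $\psi$ after $O(N)$ sweeps carries $(x,y)$ with error $\ve$. With probability $1-o(1)$ there is a density matrix $\rho'$ with $\|\rho'-|\psi\rangle\langle\psi|\,\|_1=o(1)$ such that, for all coarse $B$ and $A$,
\[
\Tr(\rho'_{(B,A)})^2\le q^{x(B)-y(A)+\ve n+o(n)}.
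\]
All three error terms are deterministic.
\end{Lemma}
\begin{proof}
The blocks divide the reference and lattice qudits into at most $2k$ \emph{parts}. In this proof $X$ runs over unions of parts, and $\rho=|\psi\rangle\langle\psi|$. The function $\E S(X)$ is submodular, and $\xi(B,A)=y(A)-x(B)$ is additive. By Edmonds' theorem \cite{Ed}, among additive $\zeta$ with $\zeta\le\E S$ and $\zeta\le\xi$, the smallest possible total deficit $(\xi-\zeta)(\text{all parts})$ is $\max_X(\xi(X)-\E S(X))$. Hence there is an additive $\zeta$ with
\[
\xi(X)-\ve n-o(n)\le\zeta(X)\le\E S(X)\qquad\text{for all }X.
\]

\emph{Step 1.} Put $\gamma=N^{d-1/4}$. Let $\tilde\rho_X$ be $\rho_X$ with the eigenvalues above $q^{-\zeta(X)+\gamma}$ set to zero. By Theorem~\ref{thm:var} and Chebyshev's inequality,
\[
\E\|\rho_X-\tilde\rho_X\|_1\le\PP(I<\E I-\gamma)=O(N^{3/2-d}).
\]
There are at most $4^k=N^{o(1)}$ sets $X$. So with probability $1-o(1)$ all these norms are at most $N^{-1/4}$. We fix such a realization.

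\emph{Step 2.} Let part $i$ have $n_i$ qudits and weight $\zeta_i\le n_i$. Choose in it a set $Y_i$ of $\max\{0,\lfloor(n_i+\zeta_i)/2-\gamma\rfloor\}$ qudits, and put $Y=\bigcup_iY_i$. Let $U=\bigotimes_iU_i$ with auxiliary independent Haar unitaries on the parts. Let $\mathcal T_i$ apply $U_i$ and then discard the qudits outside $Y_i$. Let $\mathcal D_i$ replace part $i$ by the maximally mixed state $\pi_{Y_i}$. With $\Delta_X=\bigotimes_{i\in X}(\mathcal T_i-\mathcal D_i)$,
\[
(U\rho U^*)_Y-\pi_Y=\sum_{X\ne\emptyset}\Delta_X(\rho_X)\otimes\pi_{Y\setminus X}.
\]
Each $\Delta_X$ has norm at most $4^k$ for the trace norm, so $\rho_X$ may be replaced by $\tilde\rho_X$ at total cost $o(1)$.

If $Y_i=\emptyset$ for some $i\in X$, then $\Delta_X=0$. Otherwise $2|Y\cap X|-|X|\le\zeta(X)-2\gamma$. Let $P$ run over the strings on $Y\cap X$ that are nontrivial in every part of $X$. The Cauchy--Schwarz inequality and the second moments of the Haar measure give
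\[
\E_U\|\Delta_X(\tilde\rho_X)\|_1^2\le\sum_P\E_U|\Tr(U\tilde\rho_XU^*P)|^2\le q^{2|Y\cap X|-|X|}\Tr\tilde\rho_X^2\le q^{-\gamma}.
\]
Thus $\|(U\rho U^*)_Y-\pi_Y\|_1=o(1)$ for some $U$.

\emph{Step 3.} By Uhlmann's theorem there is a state $\rho''$ with $\rho''_Y=\pi_Y$ at distance $o(1)$ from $U\rho U^*$. By (E3),
\[
\|\rho''_X\|_\infty\le q^{|X|-2|Y\cap X|}\le q^{-\zeta(X)+4k(\gamma+1)}.
\]
Since $k\gamma=o(n)$, the state $\rho'=U^*\rho''U$ has the required properties.
\end{proof}

The second lemma shows that $\beta$ sweeps extend such bounds from coarse sets to all sets.

\begin{Lemma}\label{l:stir}
Let $y$ be Lipschitz with $\sup|y|<1$. Let $\rho$ be a density matrix on $B\cup\Lambda$ with $\Tr\rho_{B\cup C}^2\le q^{-\alpha-y(C)}$ for all coarse $C$. Let $\mathsf p_s$ be the mean purity after $s$ sweeps, with the layers in the given or the reverse order. Then
\[
\mathsf p_s(C)\le q^{-\alpha-y(C)+o(n)}
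\]
uniformly in $\rho$, $\alpha$, $s\ge\beta$ and $C\subseteq\Lambda$.
\end{Lemma}
\begin{proof}
Put $f_s(C)=q^{\alpha+y(C)}\mathsf p_s(C)$. By (E3), $f_s(C)\le q^{2|C\triangle C'|}f_s(C')$. Since $f_s(\emptyset)=f_0(\emptyset)\le1$, it follows that $f_s\le q^{2n}$.

By \eqref{eq:pur} and (E3), a crossing gate at most doubles $\mathsf p(C)$. Hence $f_s(C)\le2^{s\Per(C)}f_0(C)$. By the $\ell^1$ Poincar\'e inequality in each block, $C$ differs from a coarse set in at most $c\ell\Per(C)$ sites. Together these give
\begin{equation}\label{eq:crude}
f_s(C)\le q^{c(s+\ell)\Per(C)}.
\end{equation}

For a gate on $e=\{v,v'\}$ with $v\in C$ and $v'\notin C$, the recursion \eqref{eq:pur} reads
\[
f_{\rm new}(C)=\frac{q^{-y(v')}f_{\rm old}(C\cup e)+q^{y(v)}f_{\rm old}(C\setminus e)}{q+q^{-1}}.
\]
For large $N$ the two weights sum to at most a constant $\theta<1$, because $\sup|y|<1$ and $y(v)-y(v')=o(1)$. Normalizing the weights defines a Markov chain $C=C_s,C_{s-1},\dots,C_0$, running backwards in time. If it is stopped at an index $r$ after meeting $G$ crossing gates, then
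\[
f_s(C)\le\E[\theta^Gf_r(C_r)].
\]

Consider the sweep leading from $C_r$ to $C_{r-1}$. Each boundary edge of $C_r$ either carries a crossing gate, or has had an endpoint changed by a crossing gate earlier in the sweep. So this sweep contains at least $\Per(C_r)/(4d)$ crossing gates.

Fix $\delta>0$, and stop at the first index $r\ge\ell$ with $r\Per(C_r)\le\delta n$. There $f_r(C_r)\le q^{2c\delta n}$ by \eqref{eq:crude}. If there is no such index, stop at $\ell-1$. In that case
\[
G\ge\frac{\delta n}{4d}\sum_{r=\ell}^s\frac1r\ge\frac{\delta n}{4d}\ln\frac\beta\ell,
\]
so $\theta^Gq^{2n}\le1$ for large $N$. Thus $f_s(C)\le q^{2c\delta n}$ for large $N$, and $\delta$ is arbitrary.
\end{proof}

The third lemma concerns a Markov chain on the $q^{2n}$ strings on $\Lambda$. For an edge $e$, the kernel $K_e$ leaves a string unchanged if it is trivial on $e$. Otherwise it resamples the restriction to $e$ uniformly among the $q^4-1$ nontrivial strings. Each $K_e$ is symmetric and idempotent. Let $K$ be the product of the $K_e$ over one sweep. For a function $a$ on strings put $a[C]=\sum_{\supp P\subseteq C}a(P)$.

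\begin{Lemma}\label{l:mix}
Let $a_s,b_s$, $0\le s\le\beta$, be nonnegative functions with $a_{s+1}=a_sK$ and $b_s=Kb_{s+1}$. Suppose that
\[
a_s[C]\,b_s[C]\le\Gamma q^{2|C|}\qquad\text{for all $s$ and all $C\subseteq\Lambda$.}
\]
Then $Z=\sum_Pa_s(P)b_s(P)$, which does not depend on $s$, satisfies $Z\le\Gamma q^{o(n)}$, uniformly in $a$, $b$ and $\Gamma$.
\end{Lemma}
\begin{proof}
We may assume $Z>\Gamma$. Fix a large integer $L$ and place $\lfloor N/L\rfloor^d$ disjoint cubes of side $L$ in $\Lambda$. The \emph{core} of a cube consists of its sites at distance more than $2d$ from the complement. Call a gate \emph{inner} to a cube if it lies in the cube, together with all gates of the same sweep on which it depends. Every edge of the core carries an inner gate. Kernels on disjoint edges commute. We may therefore list each sweep so that it begins with the inner gates of the first cube, then those of the second cube, and so on.

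Let $e_1,\dots,e_M$ be the resulting list for all $\beta$ sweeps. Consider the probability measure on paths of strings
\[
\nu(P_0,\dots,P_M)=Z^{-1}a_0(P_0)\prod_{j=1}^MK_{e_j}(P_{j-1},P_j)\;b_\beta(P_M).
\]
It is a Markov chain, and its law after $s$ sweeps is $a_sb_s/Z$. Its relative entropy with respect to the chain with kernels $K_{e_j}$ and uniform initial law is at most
\[
\log\bigl(q^{2n}a_0[\Lambda]\,b_\beta[\Lambda]/Z\bigr)\le4n.
\]
For each $j$, consider the mean relative entropies, with respect to $K_{e_j}$, of the law of $P_j$ given $P_{j-1}$ and of the law of $P_{j-1}$ given $P_j$. By the chain rule, applied forwards and backwards, these sum to at most $8n$. Choose a sweep that contributes at most $8n/\beta=o(n)$. Let $P$ be the string at its beginning, with law $a_sb_s/Z$.

For the $i$th cube, let $\omega_i$ be the string outside the cube when its inner gates begin. It does not change while they act. Let $\mu_0,\mu_1,\dots$ be the successive laws inside the cube, conditional on $\omega_i$, and let $K_1,K_2,\dots$ be the kernels of the inner gates. By convexity of relative entropy and Pinsker's inequality, both
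\[
\|\mu_j-\mu_{j-1}K_j\|_1\quad\text{and}\quad\|\mu_{j-1}-\mu_jK_j\|_1
\]
are $o(1)$ on average over $i$ and $\omega_i$. Since $K_j^2=K_j$, the same holds for $\|\mu_j-\mu_jK_j\|_1$, and hence for $\|\mu_j-\mu_{j-1}\|_1$. The number of inner gates is bounded in terms of $L$. So, on average, $\mu_0$ is invariant up to $o(1)$ under $K_e$ for every edge $e$ of the core.

These kernels connect all nontrivial strings on the core. A law on the core that is invariant under all of them is thus a mixture of the trivial string and the uniform law on nontrivial strings. Let $P^i$ be the restriction of $P$ to the $i$th core, which has $L'$ sites. By compactness, the Shannon entropies satisfy
\[
\sum_iH(P^i\mid\omega_i)\ge\sum_i(2L'-1)\,\PP(P^i\ne1)-o(n).
\]
The string $\omega_i$ determines $P^j$ for $j>i$. By the chain rule, the left side is at most $H(P)$.

Let $C$ be $\Lambda$ with all cores removed on which $P$ is trivial. Then $C$ is a function of $P$ containing $\supp P$, and
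\begin{equation}\label{eq:H}
H(P)\ge2\E|C|-cn/L-o(n),\qquad H(C)\le n/L^d.
\end{equation}
Jensen's inequality gives $\E\log a_s(P)+H(P\mid C)\le\E\log a_s[C]$, and likewise for $b_s$. Since $P$ has law $a_sb_s/Z$,
\begin{align*}
\log Z&=\E\log a_s(P)+\E\log b_s(P)+H(P)\\
&\le\log\Gamma+2\E|C|-2H(P\mid C)+H(P)\\
&=\log\Gamma+2\E|C|-H(P)+2H(C).
\end{align*}
By \eqref{eq:H} this is at most $\log\Gamma+cn/L+o(n)$. Let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:comp}]
Fix coarse sets $B$ and $A$. Condition on realizations of $\psi$ and $V$ for which Lemma~\ref{l:smooth} applies to $\psi$ and to the Choi state of $V$. Expectations now refer to $W$.

Let $\Lambda'$ be the reference qudits of $V$. For operators $\rho$ on $B\cup\Lambda$ and $\chi$ on $\Lambda'\cup A$, define an operator on $B\cup A$ by
\[
\omega(\rho,\chi)=q^{2n}\langle\Phi|W\rho W^*\otimes\chi|\Phi\rangle_{\Lambda\Lambda'}=\sum_P\Tr_\Lambda(W\rho W^*P)\otimes\Tr_{\Lambda'}(\chi\bar P).
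\]
For the marginals of $\psi$ and of the Choi state, this is the density matrix $\omega$ of $(B,A)$ in $VW\psi$. From now on, $\rho$ and $\chi$ denote the marginals of the two states given by Lemma~\ref{l:smooth}, and $\omega'=\omega(\rho,\chi)$. The map $\rho\otimes\chi\mapsto\omega(\rho,\chi)$ is completely positive, and it preserves the trace after averaging over $W$. Hence $\E\|\omega-\omega'\|_1=o(1)$.

For $0\le s\le\beta$ write $W=W''W'$, where $W'$ consists of the first $\beta+s$ sweeps. Put
\[
\rho_s=W'\rho W'^*,\qquad\chi_s=W''^{\top}\chi\,\overline{W''}.
\]
Moving $W''$ across $\Phi$ gives $\omega'=\sum_P\Tr_\Lambda(\rho_sP)\otimes\Tr_{\Lambda'}(\chi_s\bar P)$. Define
\[
a_s(P)=\E\|\Tr_\Lambda(\rho_sP)\|_2^2,\qquad b_s(P)=\E\|\Tr_{\Lambda'}(\chi_s\bar P)\|_2^2.
\]
Multiplying $W'$ from the left by a uniform string preserves its law and cancels the cross terms. Therefore
\[
\E\|\omega'\|_2^2=\sum_Pa_s(P)b_s(P).
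\]

For a Haar gate $U$ and a nontrivial string $P$ on its edge, the mean of $U^*PU\otimes U^*P^*U$ is the average of $P'\otimes P'^*$ over nontrivial strings $P'$. Thus $a_{s+1}=a_sK$ and $b_s=Kb_{s+1}$. By Parseval's identity,
\[
a_s[C]=q^{|C|}\E\Tr(\rho_s)_{B\cup C}^2,\qquad b_s[C]=q^{|C|}\E\Tr(\chi_s)_{C\cup A}^2.
\]
Both $W'$ and $W''^\top$ consist of at least $\beta$ sweeps of Haar gates, the latter in reverse order. Apply Lemma~\ref{l:stir} to $\rho$ with the function $y$, and to $\chi$ with the function $-y$. The terms $y(C)$ cancel, leaving
\[
a_s[C]\,b_s[C]\le q^{2|C|-\alpha+o(n)},\qquad\alpha=z(A)-x(B)-(\ve+\ve')n.
\]
Lemma~\ref{l:mix} now yields $\E\|\omega'\|_2^2\le q^{-\alpha+o(n)}$.

Fix $\delta>0$. The spectral projection $\Pi$ of $\omega$ for eigenvalues above $q^{-\alpha+\delta n}$ has rank at most $q^{\alpha-\delta n}$. Hence
\[
\E\Tr\Pi\omega\le\E\|\omega-\omega'\|_1+q^{(\alpha-\delta n)/2}\,\E\|\omega'\|_2=o(1).
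\]
So $I\ge\alpha-\delta n$ with probability $1-o(1)$, also after removing the conditioning. As $I\ge0$ and $\alpha=O(n)$, we get $\E S\ge\alpha-\delta n-o(n)$. Since $\delta$ is arbitrary, the claim follows.
\end{proof}

\section{Flows and limits, proof of Theorem~\ref{thm:main}}\label{s:proof}

Let $\sigma$ be the norm of Proposition~\ref{p:sigma}. By Theorem~\ref{thm:var}, the variances of $S/n$ and $I/n$ tend to zero. It remains to prove $\E S/n\to\m$. We use that in the initial state
\begin{equation}\label{eq:init}
S(B',C)=|B'\triangle(C\cap R)|\qquad(B'\subseteq R,\ C\subseteq\Lambda).
\end{equation}

\begin{proof}[Upper bound]
Let $u$ be smooth on $\T\times[0,t]$. Put $h=t/M$ for a large integer $M$, and $u_j=u(\cdot,jh)$. Divide the circuit into $M$ pieces of $D_j$ sweeps, with $D_j/N\to h$. Apply Lemma~\ref{l:sub} repeatedly with the sets $\{u_j>\lambda\}$, use \eqref{eq:init} and (E1) at the two ends, and integrate over $0<\lambda<1$. This gives
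\[
\E S\le\sum_{v\in R}|u_0-1_B|(v/N)+\sum_{j=1}^MF_{D_j}(u_{j-1},u_j)+\sum_{v\in\Lambda}|u_M-1_A|(v/N).
\]
By Lemma~\ref{l:thin}, the middle sum equals $n\bigl(\sum_jJ_h(u_{j-1},u_j)+O(h^{1/6})+o(1)\bigr)$. Letting $N\to\infty$ and then $h\to0$, we obtain $\limsup\E S/n\le J(u)$. Take the infimum over $u$.
\end{proof}

\begin{proof}[Lower bound]
\emph{A maximal flow.} By \eqref{eq:J}, $\m$ is the distance from $(0,1_B,1_A)$ to the linear space of triples $((\nabla u,\partial_su),u(\cdot,0)|_\Omega,u(\cdot,t))$ in a direct sum of three $L^1$-spaces. The Hahn--Banach theorem gives a measurable vector field $(Y,y)$ and functions $f_0,f_1$ with the following properties. First, $Y\cdot p+y\tau\le\sigma(p,\tau)$ for all $(p,\tau)$ almost everywhere, $|f_0|\le1_\Omega$ and $|f_1|\le1$. Second, for all smooth $u$,
\[
\int_0^t\!\!\int_\T(Y\cdot\nabla u+y\,\partial_su)=\int_\T f_1u(\cdot,t)-\int_\T f_0u(\cdot,0).
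\]
Third, $\m=\int_Af_1-\int_Bf_0$.

Testing with products of functions of space and of time shows that $y$ has a weakly continuous version $s\mapsto y_s$. It satisfies $y_0=f_0$, $y_t=f_1$ and $\partial_sy=-\operatorname{div}Y$. Moreover $|y_s|\le\sigma(0,1)=1$. Testing on $[s,s+h]$ with the linear interpolation of smooth functions $u$ and $w$ gives
\begin{equation}\label{eq:flux}
\int_\T y_{s+h}w-\int_\T y_su\le J_h(u,w).
\end{equation}

\emph{One layer.} Fix $0<\eta<1/2$ and a smooth even probability density $\varphi$ on $\T$. Put $x_s=(1-\eta)\varphi*y_s$. Each $x_s$ is smooth, with $|x_s|\le1-\eta$. Let $h=t/M\le\eta^6$ and $D'/N\to h$.

Let $B',A'\subseteq\Lambda$ be coarse. Identify them with unions of cubes of side $1/N$ in $\T$, and put $u=\varphi*1_{B'}$ and $w=\varphi*1_{A'}$. The $C^2$-norms of these functions are bounded in terms of $\varphi$. On $\Lambda$, the pair $(u,w)$ is an average of translates of $(1_{B'},1_{A'})$. Coarse sets have perimeter $o(n)$, so each translate may be replaced by a neighbouring even translate at $\ell^1$-cost $o(n)$. Convexity and translation invariance of $F_{D'}$, followed by Lemma~\ref{l:thin} and \eqref{eq:flux}, give
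\begin{align*}
F_{D'}(B',A')&\ge F_{D'}(u,w)-o(n)\\
&\ge(1-\eta)nJ_h(u,w)-c_\varphi h^{7/6}n-o(n)\\
&\ge x_{s+h}(A')-x_s(B')-c_\varphi h^{7/6}n-o(n).
\end{align*}
Thus the Choi state of $D'$ sweeps carries $(x_s,x_{s+h})$ with error $c_\varphi h^{7/6}$.

\emph{The whole circuit.} By \eqref{eq:init}, the initial state carries $(x_0,x_0)$ with error $\int_{\T\setminus\Omega}|x_0|$. Divide the circuit into $M$ pieces. Each consists of $3\beta$ sweeps followed by $D_j$ sweeps, where $D_j/N\to h$; this is possible because $\beta=o(N)$. Apply Proposition~\ref{p:comp} $M$ times. The final state then carries $(x_0,x_t)$ with error $\int_{\T\setminus\Omega}|x_0|+c_\varphi th^{1/6}$.

By Jordan measurability, $B_N$ and $A_N$ differ from coarse sets in $o(n)$ sites. Hence
\[
\liminf_{N\to\infty}\frac{\E S}n\ge\int_Ax_t-\int_Bx_0-\int_{\T\setminus\Omega}|x_0|-c_\varphi th^{1/6}.
\]
First let $h\to0$. Then let $\varphi$ run through an approximate identity, and let $\eta\to0$. We have $x_0\to f_0$ and $x_t\to f_1$ in $L^1$, and $f_0$ vanishes outside $\Omega$. So the right side tends to $\m$.
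\end{proof}

\section{Entanglement velocity and monogamy}\label{s:app}

In this section the initial state is a product state and $D=\lfloor tN\rfloor$. We write $S(A)$ for the entropy of $A_N$. The first application gives the existence of the entanglement velocity, together with linear growth up to saturation.

\begin{Corollary}
Let $A=\{x\in\T\mid0\le x_1<a\}$ with $0<a<1$, and put $v_E=\sigma(e_1,0)>0$. Then $S(A)/N^d\to\min\{2v_Et,\,a,\,1-a\}$ in $L^1$.
\end{Corollary}
\begin{proof}
The sets $A\times(0,t)$, $\emptyset$ and $\T\times(0,t)$ have these three costs. For the converse use $\sigma(p,\tau)\ge\max\{v_E|p_1|,|\tau|\}$ in \eqref{eq:J}. Fix $x_2,\dots,x_d$ and apply the coarea formula in the remaining two variables. If all time slices of a level set are nonempty proper subsets of the circle, it costs at least $2v_Et$. If some slice is empty or full, it costs at least $a$ or $1-a$, respectively.
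\end{proof}

The second application is the monogamy of mutual information. This inequality fails for general quantum states, but holds for entropies given by minimal surfaces \cite{HHM}.

\begin{Corollary}
For disjoint Jordan measurable sets $A_1,A_2,A_3\subseteq\T$,
\[
\sum_{i<j}\E S(A_i\cup A_j)\ge\sum_i\E S(A_i)+\E S(A_1\cup A_2\cup A_3)-o(N^d).
\]
\end{Corollary}
\begin{proof}
We use the cut-and-paste argument of \cite{HHM}. Let $E_{12},E_{13},E_{23}$ be competitors in \eqref{eq:m} for the three unions. Take $(E_{12}\cap E_{13})\setminus E_{23}$ as a competitor for $A_1$, and likewise for $A_2$ and $A_3$. Take the union of the three sets as a competitor for $A_1\cup A_2\cup A_3$. The underlying map $\{0,1\}^3\to\{0,1\}^4$ does not increase Hamming distances, and it matches the boundary data. Overlapping reduced boundaries have the same normal almost everywhere, up to sign. So the total cost does not increase, and Theorem~\ref{thm:main} gives the claim.
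\end{proof}

\end{document}
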